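\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\MM}{\mathfrak{M}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\exc}{exc}

\begin{document}

\title{The Factoriality of Moduli Spaces of Sheaves\\
on Surfaces, Uniformly in the Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a moduli space of semistable sheaves on an arbitrary smooth
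complex projective surface. We compute its group of Weil divisors modulo
Cartier divisors as soon as the normalized discriminant exceeds a constant
which does not depend on the rank. This group is free, and its rank is read
off from the stable factors of the sheaves. In particular, $M$ is locally
factorial for a generic polarization. We deduce this from a second result:
in the same range, the Donaldson morphism describes the rational cohomology
of the stable locus up to degree two.
\end{abstract}

\section{Introduction}

Moduli spaces of semistable sheaves are locally factorial on curves
\cite{DN} and on the projective plane \cite{Dr1}. On other surfaces this may
fail in two ways. A special polarization can produce Weil divisors with no
Cartier multiple (see \cite{Dr2}). Moreover, Perego \cite{Pe} showed that
O'Grady's spaces $M_{10}$ and $M_{6}$ are $2-$factorial without being locally
factorial, although there the polarization is generic. On K3 and abelian
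surfaces, the generic case is settled in \cite{KLS} and \cite{PR}. Ruled
surfaces are studied in \cite{Y}. All these results use the special geometry
of the surface.

On an arbitrary surface one has the asymptotic theory of Gieseker--Li
\cite{GL} and O'Grady \cite{OG} (see also \cite{La2}): the moduli space is
normal and irreducible once the discriminant exceeds a bound depending on the
rank. In rank two, Li \cite{Li2}, \cite{Li3} computed the first two Betti
numbers and the rational Picard group for large discriminant. Here we answer
the factoriality question on every surface, with one bound for all ranks.

Let $X$ be a smooth connected complex projective surface, and $\KK$ a compact
subset of its real ample cone. A \emph{polarization} is a rational class
$\omega\in\KK$. For $v=(r,L,c_{2})$, with $L\in Pic(X)$, let
$$\Delta=\Delta(v):=\frac{2rc_{2}-(r-1)L^{2}}{2r^{2}},\qquad
d(v):=2r^{2}\Delta-(r^{2}-1)\chi(\OO_{X}).$$
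Let $M=M_{\omega}(v)$ be the moduli space of Gieseker semistable sheaves with
rank $r$, determinant $L$ and second Chern class $c_{2}$, and $M^{s}$ its
stable locus. Let $s$ be the dimension of the subspace of $H^{ev}(X,\Q)$
spanned by the Chern characters of all stable factors of these sheaves. Thus
$s=1$ if $\omega$ is $v-$generic, for instance if $X$ has Picard number one.

\begin{thm}\label{thm:A}
There is a constant $\Delta_{0}$, depending only on $X$ and $\KK$, with the
following property. For every polarization $\omega$, every $r\geq2$ and every
$v$ of rank $r$ with $\Delta(v)\geq\Delta_{0}$, the space $M$ is a normal
projective variety and
$$Cl(M)/Pic(M)\simeq\Z^{s-1}.$$
In particular, $M$ is locally factorial if $s=1$, and it is not
$\Q-$factorial if $s>1$.
\end{thm}

So the $2-$factoriality found in \cite{Pe} is confined, on any surface, to
bounded values of $\Delta$. Our hypothesis asks that $2rc_{2}-(r-1)L^{2}$ be
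at least a constant times $r^{2}$. No smaller order of growth is possible: on
a K3 surface a non-rigid stable sheaf has $\Delta\geq1$. We do not make
$\Delta_{0}$ explicit.

Theorem \ref{thm:A} rests on the Donaldson morphism. For a family $\E$ on
$T\times X$ and $x\in H^{ev}(X,\Q)$ (resp.\ $x\in H^{1}(X,\Q)$), let
$\theta(x)$ be the component of degree $2$ (resp.\ $1$) of
$p_{T*}(ch(\E)\cdot x\cdot td(X))$. Let $v^{\perp}\subseteq H^{ev}(X,\Q)$ be
defined by $\int ch(v)\cdot x\cdot td(X)=0$. For $x$ in $v^{\perp}$ or in
$H^{1}(X,\Q)$, the class $\theta(x)$ is unchanged if $\E$ is twisted by a
line bundle on $T$, and it defines a class on $M^{s}$.

\begin{thm}\label{thm:B}
Under the same hypotheses, $M^{s}$ is non-empty and connected, and $\theta$
and the cup product give isomorphisms
$$H^{1}(X,\Q)\simeq H^{1}(M^{s},\Q),\qquad
v^{\perp}\oplus\Lambda^{2}H^{1}(X,\Q)\simeq H^{2}(M^{s},\Q).$$
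\end{thm}

Several ideas are borrowed. Bounding the obstructed locus through its tangent
space goes back to Donaldson \cite{Do} and Zuo \cite{Z}. The use of double
duals, and of elementary transformations along a curve to reach non-locally
free sheaves, is O'Grady's \cite{OG}. Lefschetz-type arguments with the
Donaldson line bundle appear in \cite{Li2}. The passage from the Quot-scheme
to $M$ follows \cite{DN}, \cite{Dr2} and \cite{KLS}. To these we add
estimates which are uniform in the rank, and an induction on the rank which
compares the cohomology of $M^{s}$ with that of a Hilbert scheme of points.

Section 2 collects the uniform estimates. In section 3 we show that the moduli
stack is a locally factorial local complete intersection. Theorem \ref{thm:B}
is proved in section 4, and Theorem \ref{thm:A} in section 5. A lemma on
one-dimensional sheaves is postponed to an appendix.

\section{Generalities}

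Here we fix the notation, and we bound spaces of sections linearly in the
rank.

\subsection{Notation and known results}

We may assume that $\KK$ is convex and contains a very ample class $H$. We
write $E(j):=E(jH)$, $K:=K_{X}$ and $\nu(E):=c_{1}(E)/\rk(E)$. Degrees and
slopes refer to $H$ unless otherwise stated. Twisting by a line bundle, we
assume that $\nu(v)$ lies in a fixed bounded set.

The symbols $\lesssim$, $O(\cdot)$ and the word \emph{bounded} refer to
constants depending on $X$, $\KK$, $H$ and on previously fixed constants,
\emph{never on $r$ or $\Delta$}. For torsion free sheaves $F,G$, with
$\zeta:=\nu(G)-\nu(F)$, the Riemann-Roch formula reads
\begin{equation}\label{eq:rr}
\chi(F,G)=\rk(F)\rk(G)\Big(\chi(\OO_{X})+\frac{\zeta(\zeta-K)}{2}
-\Delta(F)-\Delta(G)\Big).
\end{equation}

Let $\MM_{\omega}(v)$ be the stack of semistable sheaves of class $v$. For
$a\geq0$, let $\XX_{a}(v)$ be the stack of torsion free sheaves of class $v$
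whose Harder-Narasimhan (HN) slopes differ from $\mu(v)$ by at most $a$. Both
are of finite type. We divide the automorphism groups by the scalars, so that
$M^{s}$ is open in $\MM_{\omega}(v)$. Cohomology has rational coefficients.

A sheaf $E$ is \emph{obstructed} if there is a non-scalar morphism
$E\to E\otimes K$. It is \emph{$a-$decomposable} if, for some polarization
$\omega$, it has a filtration with at least two factors $F_{i}$, all torsion
free and $\mu_{\omega}-$semistable, with
$|\mu_{\omega}(F_{i})-\mu_{\omega}(E)|\leq a$. This only depends on $E^{**}$,
and it defines a countable union of constructible sets.

A sheaf in $\XX_{a}(v)$ which is not $\mu_{H}-$stable is $a-$decomposable. By
\cite{HL}, Lemma 4.C.5, a sheaf which is $\mu-$semistable for one polarization
and fails to be $\mu-$stable for some polarization is $0-$decomposable.

\begin{thm}\label{thm:langer}(\textbf{Langer}).
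Let $E$ be $\mu_{H}-$semistable and $C\in|H|$ general. Let $r_{i},\mu_{i}$ be
the ranks and slopes of the HN factors of $E_{|C}$. Then
$\sum r_{i}(\mu_{i}-\mu(E))^{2}\leq2H^{2}r\Delta$.
\end{thm}

\begin{proof}
This is \cite{La1}, Theorem 3.1, in characteristic zero.
\end{proof}

\subsection{Estimates which are uniform in the rank}

\begin{lem}\label{lem:hom}
Let $F,G$ be torsion free, with
$\mu_{\omega,\max}(G)-\mu_{\omega,\min}(F)\leq t$ for a polarization $\omega$
and some $t\geq0$. Then $hom(F,G)\lesssim\rk(F)\rk(G)(t+1)^{2}$.
\end{lem}

\begin{proof}
Tensor products preserve $\mu-$semistability, so we may assume $F=\OO_{X}$.
Let $G'\subseteq G$ be generated by $H^{0}(G)$. Since $c_{1}(G')$ is
effective, $c_{1}(G')\cdot H\lesssim c_{1}(G')\cdot\omega\leq t\rk(G)$. For
general $C\in|H|$ the bundle $G'_{|C}$ is globally generated, hence
$h^{0}(G'_{|C})\leq\deg(G')+\rk(G')$. Therefore
$h^{0}(G)-h^{0}(G(-1))\lesssim(t+1)\rk(G)$. After $O(t+1)$ twists no section
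is left.
\end{proof}

\begin{lem}\label{lem:gen}
Let $E$ be $\mu_{H}-$semistable of class $v$, with $\Delta\geq1$.
\begin{enumerate}
\item There are $r$ generically independent sections
$s_{i}\in H^{0}(E(b_{i}))$, with $b_{i}\geq0$ and
$\sum b_{i}^{2}\lesssim r\Delta$.
\item For $j\geq0$ we have
$h^{0}(E(j))-h^{0}(E(j-1))\lesssim r(j+\sqrt{\Delta})$.
\item For every curve $D$ and every $m\geq0$ we have
$$h^{0}(E^{**}(m)(-D))\leq\chi(E(m))-rm+O(r\Delta),$$
with a constant independent of $m$ and $D$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C\in|H|$ be general, of genus $g$. Item 2 follows from
$h^{0}(E_{|C}(j))\lesssim\sum r_{i}(|\mu_{i}|+j+1)$ and Theorem
\ref{thm:langer}. Let $\rho(j)$ be the corank of the HN piece of $E_{|C}(j)$
with slopes at least $2g$. This piece is globally generated and has no
$H^{1}$. The $i-$th factor contributes to $\rho(j)$ only for
$j\lesssim|\mu_{i}|+1$, so that
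\begin{equation}\label{eq:rho}
\sum_{j\geq0}(j+1)\rho(j)\lesssim r\Delta,\qquad
\sum_{j\geq0}h^{1}(E_{|C}(j))\lesssim r\Delta.
\end{equation}
Let $c(j)$ be the dimension of the cokernel of
$H^{0}(E(j))\to H^{0}(E_{|C}(j))$. Since $h^{0}(E(j))=\chi(E(j))$ for large
$j$, we have
$$\sum_{j\geq0}c(j)=h^{0}(E(-1))-\chi(E(-1))
+\sum_{j\geq0}h^{1}(E_{|C}(j))\lesssim r\Delta.$$

Let $k(j)$ be the corank of the subsheaf generated by $H^{0}(E(j))$, and
$i:=\lfloor j/2\rfloor$. At least $k(j)-\rho(i)$ sections of $E_{|C}(i)$ are
generically independent modulo this subsheaf. Multiplying them by
$H^{0}(\OO_{C}(j-i))$ gives $c(j)\geq(k(j)-\rho(i))j/2$. Hence
$\sum(2j+1)k(j)\lesssim r\Delta$. If the $s_{i}$ are chosen successively of
lowest possible degree, this sum is $\sum b_{i}^{2}$, and item 1 follows.

Finally $C$ meets $D$, so
$h^{0}(E_{|C}(j)(-D))\leq h^{0}(E_{|C}(j))-r+\rho(j)$. Summing over
$1\leq j\leq m$ and using (\ref{eq:rho}) and $h^{0}(E^{**})\lesssim r$, we
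get item 3.
\end{proof}

\begin{lem}\label{lem:sect}
Fix $\Delta'\geq1$. For each $r\geq2$ there is $m>0$, bounded independently
of $r$, with the following property. If $E$ is $\mu_{H}-$semistable of rank
$r$ with $1\leq\Delta\leq\Delta'$, then $H^{2}(E(m))=0$, and the sections of
$E(m)$ vanishing along some curve form a set of dimension at most
$\chi(E(m))-3$. For $r=2$ we may also assume $c_{2}(E(m))>0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:gen} there is a bounded $m$ such that $H^{2}(E(m))=0$ and
$h^{0}(E^{**}(m)(-D))\leq\chi(E(m))-r$ for every curve $D$. If this space is
non-zero, $D$ has bounded degree by semistability. Such curves form a family
of bounded dimension $R$. This settles the case $r\geq R+3$.

The sheaves of rank $r<R+3$ form a bounded family. For these, take $m$ so
large that $E(m)$ has no higher cohomology and that its sections generate the
fibers at any three distinct points. Fix six general curves in $|H|$. Every
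curve meets their union in at least three points. Triples of such points
depend on $3$ parameters, and each triple imposes $3r\geq6$ conditions.
\end{proof}

\section{The local factoriality of the moduli stack}

We show that obstructed sheaves and decomposable sheaves lie in codimension
at least $4$.

\subsection{Obstructed vector bundles}

\begin{prop}\label{prop:obs}
For every $N$ there are constants $a_{*},\Delta_{*}$ with the following
property. Let $r\geq2$ and $\Delta\geq\Delta_{*}$. Let $Z$ be an irreducible
subvariety of the moduli space of $\mu_{H}-$stable vector bundles of class
$v$, with $\dim Z\geq2r^{2}\Delta-Nr^{2}$. Then a very general $E\in Z$ is
$a_{*}-$decomposable or unobstructed.
\end{prop}

\begin{proof}
Suppose that $E$ is neither. We will choose constants in the following order:
$m_{0}$, $m\geq3m_{0}$, $\delta\leq1/4$, $a_{*}>mH^{2}/\delta$, and
$\Delta_{*}$. We first remark:
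\begin{itemize}
\item[$(\ast)$] a non-zero morphism $E\to E(j)$, $0\leq j\leq m$, has generic
corank less than $\delta r$.
\end{itemize}
Indeed, put $\mu:=\mu(E)$. The image has HN slopes in $[\mu,\mu+mH^{2}]$. If
the kernel had rank at least $\delta r$, its slope would exceed $\mu-a_{*}$,
so its HN piece $E'$ with slopes at least $\mu-a_{*}$ would be non-zero. The
HN filtrations of $E'$ and $E/E'$ would make $E$ $a_{*}-$decomposable.

Let $V:=\mathscr{E}nd(E)$. By (\ref{eq:rr}) and Lemma \ref{lem:hom},
$h^{1}(V\otimes B)=2r^{2}\Delta+O(r^{2})$ for $B$ in a bounded set of line
bundles. So $T:=T_{E}Z$ has codimension $O(r^{2})$ in $H^{1}(V)$. As $E$ is
very general, all sections of twists of $V$, $E$ and $E^{*}$ extend along
$Z$. Thus for $\xi\in T$ the Yoneda products satisfy
\begin{equation}\label{eq:comm}
\varphi\xi=\xi\varphi,\qquad\xi\sigma=0,\qquad\tau\xi=0
\end{equation}
for all $\varphi:E\to E(j)$, $\sigma:\OO_{X}(-j)\to E$ and
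$\tau:E\to\OO_{X}(j)$.

\medskip
\textit{Step 1. If $D$ is an effective divisor of bounded degree and $B$ is
bounded, then $h^{0}(D,V\otimes B)=O(r^{2})$. Hence multiplication by an
equation of $D$ has a kernel of dimension $O(r^{2})$ on $H^{1}(V\otimes B)$.}

Filtering $\OO_{D}$, we may replace $D$ by the normalization $\Gamma$ of an
integral curve $\overline{\Gamma}$. These normalizations are parameterized by
a scheme $S$ of finite type. Stratify $Z\times S$ by the HN type of
$E_{|\Gamma}$. As $E$ is very general, every component of a stratum through
$(E,\Gamma)$ dominates $Z$. So the stratum of $E$ in $Z\times\{\Gamma\}$ has
codimension at most $\dim S$.

Let $V_{+}\subseteq V_{|\Gamma}$ be the subsheaf preserving the HN filtration.
Tangent vectors to the reduced stratum lie in the kernel of
$$H^{1}(X,V)\longrightarrow H^{1}(\Gamma,V/V_{+}),$$
so this map has rank $O(r^{2})$. Its cokernel has dimension at most
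$h^{2}(V(-\overline{\Gamma}))=O(r^{2})$. Therefore
$h^{1}(V/V_{+})=O(r^{2})$. By Riemann-Roch, the HN factors of $E_{|\Gamma}$
satisfy $\sum r_{i}r_{j}|\mu_{i}-\mu_{j}|=O(r^{2})$. A semistable bundle of
rank $k$ and slope $t$ on $\Gamma$ has at most $k(|t|+1)$ independent
sections, and the claim follows.

\medskip
\textit{Step 2. There are two non-commuting twisted endomorphisms of bounded
degree.}

Fix $m_{0}>0$ with $m_{0}H-K$ effective. Since $E$ is obstructed, there is a
non-scalar $\varphi:E\to E(m_{0})$. We claim that $(\ad\varphi)^{2}$ has
generic rank at least $r^{2}/2$.

If all geometric eigenspaces at the generic point have dimension at most
$r/4$, then $\ker(\ad\varphi)$ has rank at most $r^{2}/4$, and the claim
holds. Otherwise, take an eigenvalue with a larger eigenspace. Its minimal
polynomial $p$ has degree at most $3$, and its coefficients are sections of
the $\OO_{X}(im_{0})$. By $(\ast)$ we get $p(\varphi)=0$. So $\varphi$ is
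semisimple with two or three eigenvalues of equal multiplicity, and the claim
holds again.

Suppose that every section of $V\otimes K(j)$ commutes with $\varphi$. By
Serre duality, $\ad\varphi:H^{2}(V(-j-m_{0}))\to H^{2}(V(-j))$ is zero. Let
$C\in|H|$ be general. The image of
$\ad\varphi:H^{1}(jC,V(-m_{0}))\to H^{1}(jC,V)$ then lifts to $H^{1}(X,V)$.
By (\ref{eq:comm}), $\ad\varphi$ has rank $O(r^{2})$ on $H^{1}(X,V)$. Hence
$$(\ad\varphi)^{2}:H^{1}(jC,V(-m_{0}))\longrightarrow H^{1}(jC,V(m_{0}))$$
has rank $O(r^{2})$, with a constant independent of $j$.

This rank equals $h^{1}(jC,V(m_{0}))-h^{1}(W_{|jC})$, where $W$ is the
cokernel of the morphism of sheaves $(\ad\varphi)^{2}$. The first term is at
least $r^{2}(j^{2}H^{2}/2-O(j))$. By Step 1, the second is at most
$$\sum_{0\leq i<j}h^{1}(W_{|C}(-i))\leq
\sum_{0\leq i<j}\Big(h^{1}(C,V(m_{0}))+iH^{2}\frac{r^{2}}{2}\Big)
\leq r^{2}\Big(\frac{j^{2}H^{2}}{4}+O(j)\Big).$$
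This is absurd for a large bounded $j$. So there are a bounded $m\geq3m_{0}$
and $\psi:E\to E(m-m_{0})$ such that $\gamma:=[\varphi,\psi]:E\to E(m)$ is
non-zero. By $(\ast)$, its generic corank $k$ is less than $\delta r$.

\medskip
\textit{Step 3. We have $\gamma\xi=\xi\gamma=0$ for all $\xi$ in a subspace
$T'\subseteq T$ of codimension $O(r^{2})$.}

Fix $0\neq t\in H^{0}(\OO_{X}(m_{0}))$. By Step 1, $tT$ has codimension
$O(r^{2})$ in $H^{1}(V(m_{0}))$. Let $T'$ consist of the $\xi\in T$ such that
$\varphi\xi=t\xi'$ with $\xi'\in T$. For these, (\ref{eq:comm}) gives
$$\psi\varphi\xi=t\psi\xi'=t\xi'\psi=\varphi\xi\psi=\varphi\psi\xi.$$

\textit{Step 4. The space $T'$ is too small.} In this step, constants depend
on $\delta$ only when we write $O_{\delta}$.

Apply Lemma \ref{lem:gen} to $E$ and to $E^{*}$, and select $k$ of the
sections in each case. We get $P=\bigoplus_{i=1}^{k}\OO_{X}(-b_{i})$,
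$P'=\bigoplus_{i=1}^{k}\OO_{X}(b'_{i})$ and morphisms
$$\beta=(\gamma,\sigma):E_{1}:=E(-m)\oplus P\longrightarrow E,\qquad
\beta'=(\gamma,\tau):E\longrightarrow E_{2}:=E(m)\oplus P',$$
with $\beta$ generically surjective, $\beta'$ injective, and
$\sum(b_{i}^{2}+b_{i}'^{2})\lesssim r\Delta$. In particular
$\sum(b_{i}+b'_{i})\lesssim r\sqrt{\Delta}$.

Let $\xi\in T'$. Then $\beta'\xi=0$, so $\xi=\partial u$ for some
$u:E\to\coker\beta'$. As $\xi\beta=0$, the morphism $u\beta$ lifts to
$E_{1}\to E_{2}$. The class of the lift defines a linear map
$$T'\longrightarrow\Hom(E_{1},E_{2})\big/
\big(\Hom(E,E_{2})\beta+\beta'\Hom(E_{1},E)\big).$$
We bound the dimension of the target block by block. The diagonal blocks give
$$hom(E(-m),E(m))+hom(P,P')\lesssim r^{2}+kr\Delta.$$
Modulo these, the block $\Hom(P,E(m))$ contributes at most the cokernels of
the maps $\gamma:H^{0}(E(b_{i}))\to H^{0}(E(b_{i}+m))$. By item 2 of Lemma
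\ref{lem:gen}, and Lemma \ref{lem:hom} for $\ker\gamma$, each has dimension
$\lesssim r(b_{i}+\sqrt{\Delta})+k(b_{i}+1)^{2}$. The last block is treated
dually. So the kernel $T''$ of our map has codimension
$\lesssim\delta r^{2}\Delta+r^{2}\sqrt{\Delta}$ in $T'$.

For $\xi\in T''$ we can choose $u$ with $u\beta=0$. Then $u$ is a morphism
from $A:=\coker\beta$ to the torsion subsheaf $B$ of $\coker\beta'$. The sheaf
$B$ is pure, because $E$ and $E_{2}$ are locally free. The image of $\gamma$
and its saturation have bounded slopes, so
$$\deg A+\deg B\lesssim r+\sum(b_{i}+b_{i}')\lesssim r\sqrt{\Delta}.$$
Moreover
$$h^{1}(A)\leq h^{1}(E)+h^{2}(E_{1})\lesssim r\Delta,\qquad
h^{0}(B)\leq h^{1}(E)+h^{0}(E_{2})\lesssim r\Delta.$$

For an integral curve $\Gamma$, let $l_{\Gamma}$ be the length of the torsion
of $\coker\gamma$ at its generic point. Then
$\sum l_{\Gamma}\deg\Gamma\lesssim r$. Let $D$ be the union of the curves with
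$l_{\Gamma}>\delta r$, so $\deg D\lesssim1/\delta$. Let $f$ be an equation of
$\lceil1/\delta\rceil D$.

At the generic point of any curve, $f\cdot\coker\gamma$ is generated by
$O(\delta r)$ elements. Indeed its free part has rank $k$, and along $D$ only
$O(\delta r)$ elementary divisors of the torsion have exponent larger than
$1/\delta$. The same holds for the transpose of $\gamma$. Locally at such a
point, $A$ is a quotient of $\coker\gamma$, and $B$ is isomorphic to the
cokernel of the transpose of $\beta'$. So $fA$ and $fB$ are generated there by
$O(\delta r)$ elements too.

Now $f\xi=\partial(fu)$, and $fu$ comes from $\Hom(fA,fB)$. Here $fA$ is a
quotient of $A$, and $fB$ embeds in $B(j)$ with $j=O_{\delta}(1)$. By Lemma
\ref{lem:app},
$$hom(fA,fB)\leq O(\delta r^{2}\Delta)+O_{\delta}(r^{2}\sqrt{\Delta}).$$
By Step 1 the kernel of $\xi\mapsto f\xi$ has dimension $O_{\delta}(r^{2})$.
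Altogether,
$$2r^{2}\Delta\leq O(\delta r^{2}\Delta)+O_{\delta}(r^{2}\sqrt{\Delta}).$$
Choosing first $\delta$ small and then $\Delta_{*}$ large, we reach a
contradiction.
\end{proof}

\subsection{Decomposable sheaves}

The \emph{excess} $\exc$ of a locus of sheaves of class $v$ is its dimension
as a stack, minus $d(v)$. If we let the determinant vary in its algebraic
class and keep the scalar automorphisms, it is the dimension minus
$p_{g}-\chi(v,v)$. By Lemma \ref{lem:hom}, the $\mu_{\omega}-$semistable
sheaves have excess at most $c_{0}r^{2}$, for a constant $c_{0}$.

\begin{prop}\label{prop:dim}
For every $a$ there is $\Delta(a)$ such that, for $r\geq2$ and
$\Delta\geq\Delta(a)$, the $a-$decomposable sheaves and the obstructed
$\mu_{H}-$stable sheaves have excess at most $-4$.
\end{prop}

\begin{proof}
\textit{Step 1.} Let $Z$ be a component of the locus of obstructed
$\mu_{H}-$stable sheaves, of excess at least $-r^{2}$. So
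$\dim Z\geq2r^{2}\Delta-Nr^{2}$ for a constant $N$. Let $a_{*}$ be given by
Proposition \ref{prop:obs}, and let $\ell$ be the generic length of
$E^{**}/E$.

The quotients of length $\ell$ of a vector bundle depend on $(r+1)\ell$
parameters (\cite{HL}, Theorem 6.A.1). So the double duals, which have
discriminant $\Delta-\ell/r$, move in a family of dimension at least
$$2r^{2}(\Delta-\ell/r)+(r-1)\ell-Nr^{2}.$$
The bound $c_{0}r^{2}$ on the excess gives $\ell\lesssim r$. By Proposition
\ref{prop:obs}, if $\Delta$ exceeds a constant $\Delta_{*}'$, a very general
member of $Z$ is $a_{*}-$decomposable.

\textit{Step 2.} We prove by induction on $r$ that, for a suitable constant
$\Delta_{1}$ and every polarization $\omega$, the $\mu_{\omega}-$semistable
sheaves satisfy
\begin{equation}\label{eq:ind}
\exc\leq\tfrac{1}{4}r^{2}(\Delta_{1}-\Delta)_{+},
\end{equation}
where $t_{+}:=\max(t,0)$. In rank one the excess is $0$.

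Assume (\ref{eq:ind}) in ranks less than $r$. Consider the $a-$decomposable
sheaves whose factors $F_{1},\dots,F_{n}$ have given invariants
$r_{i},\nu_{i},\Delta_{i}$, for a given $\omega$. Counting iterated extensions
bounds their excess by
$$\sum_{i}\exc_{i}+(n-1)p_{g}
+\sum_{i<j}\big(\chi(F_{i},F_{j})+ext^{2}(F_{j},F_{i})\big),$$
where $\exc_{i}$ is the excess of the stack of the $F_{i}$. By Lemma
\ref{lem:hom}, $ext^{2}(F_{j},F_{i})=O_{a}(r_{i}r_{j})$. Let $|\zeta|^{2}$ be
minus the square of the projection of $\zeta$ to $\omega^{\perp}$. By
(\ref{eq:rr}),
$$-\chi(F_{i},F_{j})\geq r_{i}r_{j}\Big(\Delta_{i}+\Delta_{j}
+\tfrac{1}{4}|\nu_{i}-\nu_{j}|^{2}-O_{a}(1)\Big).$$

Put $w_{i}:=r_{i}/r$, and let $w_{h}$ be the largest. Set
$$u:=1-w_{h},\qquad y:=w_{h}\Delta_{h},\qquad
x:=\sum_{i\neq h}w_{i}\Delta_{i}+\frac{1}{2}\sum_{i}w_{i}|\nu_{i}-\nu|^{2}.$$
By Bogomolov's inequality $\Delta_{i}\geq0$. The identity
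$\Delta=\sum w_{i}\Delta_{i}-\frac{1}{2}\sum w_{i}(\nu_{i}-\nu)^{2}$ gives
$x+y\geq\Delta$. Since $w_{i}\leq1/2$ for $i\neq h$,
$$\sum_{i<j}w_{i}w_{j}\Big(\Delta_{i}+\Delta_{j}
+\tfrac{1}{4}|\nu_{i}-\nu_{j}|^{2}\Big)\geq uy+\frac{x}{2}.$$
Both $\sum_{i<j}w_{i}w_{j}$ and $\sum_{i\neq h}w_{i}^{2}$ are at most $u$. For
$i\neq h$ we use $\exc_{i}\leq c_{0}r_{i}^{2}$. For $i=h$, induction gives
$$\exc_{h}/r^{2}\leq\tfrac{1}{4}(\Delta_{1}-y)_{+}
\leq\tfrac{1}{4}(\Delta_{1}-\Delta)_{+}+\tfrac{1}{4}x.$$
As $uy+x/4\geq u\Delta/4$, our locus satisfies
\begin{equation}\label{eq:dec}
\exc\leq\tfrac{1}{4}r^{2}(\Delta_{1}-\Delta)_{+}
-r^{2}u\big(\tfrac{1}{4}\Delta-c(a)\big),
\end{equation}
where the constant $c(a)$ does not depend on $\Delta_{1}$.

Take $\Delta_{1}:=4c_{0}+\max(4c(a_{*}),\Delta_{*}')$. If
$\Delta\leq\Delta_{1}-4c_{0}$, then (\ref{eq:ind}) follows from the bound
$c_{0}r^{2}$. Otherwise it follows from (\ref{eq:dec}) and Step 1, because
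unobstructed stable sheaves have excess $0$. This completes the induction.

Finally $u\geq1/r$. So (\ref{eq:dec}), applied to $\max(a,a_{*})$, and Step 1
give the statement.
\end{proof}

\begin{cor}\label{cor:lci}
Let $r\geq2$ and $\Delta\geq\Delta(a)$, and put
$\mathfrak{Y}:=\XX_{a}(v)\cup\MM_{\omega}(v)$. Let $U$ be the smooth scheme of
unobstructed sheaves which are $\mu-$stable for both $H$ and $\omega$.
\begin{enumerate}
\item The stack $\mathfrak{Y}$ is a normal, locally factorial local complete
intersection of pure dimension $d(v)$, and $\mathfrak{Y}\setminus U$ has
codimension at least $4$.
\item For $i\leq2$, all open substacks between $U$ and $\mathfrak{Y}$ have the
same cohomology in degree $i$. We denote it $H^{i}(v)$.
\end{enumerate}
\end{cor}

\begin{proof}
Obstructions lie in the traceless part of $Ext^{2}(E,E)$ (\cite{HL}, section
4.5). So $\mathfrak{Y}$ has dimension at least $d(v)$ everywhere, and it is a
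local complete intersection where equality holds. Proposition \ref{prop:dim}
gives equality, and the codimension. A complete intersection which is regular
in codimension $3$ is factorial (\cite{SGA}, XI, 3.14).

On a local complete intersection the shifted constant sheaf is perverse
(\cite{Di}, Theorem 5.1.20). Hence cohomology with support in a closed subset
of codimension at least $4$ vanishes in degrees less than $4$. This gives
item 2.
\end{proof}

\section{Description of $H^{2}(M^{s},\Q)$}

We first lower $c_{2}$ to a bounded discriminant, and then split off a line
bundle. Throughout this section $i\leq2$.

\subsection{Null classes}

A cohomology class on a variety is \emph{null} if it pulls back to zero on
every smooth projective variety. We use the same word for a locus of sheaves,
testing on flat families. If $Y$ is projective, $\alpha\in H^{i}(Y)$ is null
if and only if it has weight less than $i$. This can be checked on any smooth
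projective variety mapping onto $Y$ (\cite{De}, 8.2.5).

\begin{lem}\label{lem:ih}
Let $Y$ be an irreducible projective variety, $B\subseteq Y$ a closed subset
and $Y^{0}:=Y\setminus B$. Suppose that there is a quasi-finite morphism
$Y^{0}\to\PP^{n}$ whose hyperplane class $\eta$ satisfies $\eta^{N}=0$ in
$H^{2N}(Y^{0})$, with $N+i\leq\dim Y$. If $\alpha\in H^{i}(Y)$ is null on $B$,
then it is null.
\end{lem}

\begin{proof}
Modulo lower weights, $\alpha$ comes from some $\alpha_{c}\in H^{i}_{c}(Y^{0})$,
and $\eta^{N}\alpha_{c}=0$. By Zariski's Main Theorem, $Y^{0}$ is dense and
open in a variety $\overline{Y}$ which is finite over $\PP^{n}$. By Hard
Lefschetz \cite{BBD}, the image of $\alpha_{c}$ in $IH^{i}(\overline{Y})$ is
zero. The kernel of $H^{i}(\overline{Y})\to IH^{i}(\overline{Y})$ is the part
of weight less than $i$ (see \cite{W}). So $\alpha$ vanishes on a resolution
of the closure of $Y^{0}$ in $Y\times\overline{Y}$.
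\end{proof}

Suppose $\Delta\geq\Delta(0)$. There is a projective scheme $Y_{v}$ carrying a
family of $H-$semistable sheaves, such that $Y_{v}\to M_{H}(v)$ is surjective
and finite over the stable locus, whose preimage is dense. To get it, take
Kirwan's partial desingularization (\cite{Ki}, \cite{ER}) and a finite scheme
cover of the resulting Deligne-Mumford stack. Pull-back by a proper surjection
onto a smooth variety is injective. Applying this over $U$, we see that
\begin{equation}\label{eq:null}
\text{a class in $H^{i}(v)$ which is null on $\MM_{H}(v)$ is zero.}
\end{equation}

\subsection{Restriction to non-locally free sheaves}

Fix a smooth curve $C\in|nH|$, of genus $g$, with $C^{2}\geq g+3$. Put
$a_{0}:=C\cdot H$.

\begin{prop}\label{prop:bound}
There is a constant $\Delta_{2}\geq\max(\Delta(a_{0}),\Delta(0),1)$ such that,
for $r\geq2$ and $\Delta\geq\Delta_{2}$, a class
$\alpha\in H^{i}(\XX_{a_{0}}(v))$ which is null on the non-locally free
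sheaves is zero.
\end{prop}

\begin{proof}
\textit{Step 1.} Let $\E$ be a family of $H-$semistable sheaves over a smooth
connected projective variety $T$. Suppose that its general member is locally
free, with non-stable restriction to $C$. We show that $\alpha$ vanishes on
$T$.

After an alteration of $T$, there is an exact sequence of flat families
$$0\longrightarrow\mathscr{A}\longrightarrow\E_{|T\times C}\longrightarrow
\mathscr{B}\longrightarrow0,$$
where for general $t$ the sheaves $\mathscr{A}_{t},\mathscr{B}_{t}$ are bundles
on $C$ of positive ranks $r',r''$, with
$\mu(\mathscr{A}_{t})\geq\mu(\mathscr{B}_{t})$. Let
$\E':=\ker(\E\to\mathscr{B})$. Then $\mathscr{A}$ is a quotient of
$\E'_{|T\times C}$, with kernel $\mathscr{B}(-C)$. This gives a section of the
relative Quot-scheme of $\E'_{|T\times C}$. Let $Y$ be an irreducible
component containing it. Deformation theory on $C$ gives
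$$\dim Y-\dim T\geq\chi(\mathscr{B}_{t}(-C),\mathscr{A}_{t})
\geq r'r''(C^{2}+1-g)\geq r'r''+3.$$

For $y\in Y$ over $t$, with quotient $A_{y}$, put
$G_{y}:=\ker(\E'_{t}\to A_{y})(C)$. As
$\E_{t}(-C)\subseteq G_{y}\subseteq\E_{t}(C)$, we obtain a family in
$\XX_{a_{0}}(v)$. It restricts to $\E$ on the section. Let $Y^{0}$ be the open
set where $G_{y}$ is locally free. There $A_{y}$ is a vector bundle on $C$.

Each $p\in C$ gives a morphism from $Y^{0}$ to the Grassmannian of quotients
of $\E'_{|T\times\{p\}}$. Since $Y$ is irreducible and dominates $T$, the image
has dimension at most $\dim T+r'r''$. By Noetherianity, finitely many of these
morphisms separate the points of $Y^{0}$. Polarize the Grassmannians by the
Pl\"ucker class plus one sufficiently ample class on $T$. As $C$ is connected,
these polarizations have the same class in $H^{2}(Y^{0})$. So Lemma
\ref{lem:ih} applies with $N=\dim T+r'r''+1$. Thus $\alpha$ is null on $Y$,
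and it vanishes on $T$.

\textit{Step 2.} Let $Y$ be a component of $Y_{v}$, and let $Y^{0}$ be the open
set of locally free sheaves with stable restriction to $C$. By Step 1,
$\alpha$ is null on $Y\setminus Y^{0}$.

A power of the Donaldson line bundle defines a morphism on $M_{H}(v)$ which is
injective on $\mu-$stable bundles (\cite{Li1}; \cite{HL}, section 8.2). It is
therefore quasi-finite on $Y^{0}$. There its hyperplane class is a multiple of
$c_{2}(\mathscr{E}nd\,\E)/[C]$, so it comes from the moduli space of stable
bundles on $C$. That space has dimension $O(r^{2})$, while $\dim Y=d(v)$. For
$\Delta_{2}$ large, Lemma \ref{lem:ih} shows that $\alpha$ is null on $Y$. As
in the proof of (\ref{eq:null}), $\alpha=0$.
\end{proof}

Let $\mathscr{G}$ be a flat family of torsion free sheaves over $S$. Then
$\PP(\mathscr{G})\to S\times X$ parameterizes subsheaves of colength one. Its
fibers are projective spaces, and we let $\xi$ be its hyperplane class. By the
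Leray spectral sequence, the map
\begin{equation}\label{eq:leray}
H^{i}(S\times X)\oplus\xi H^{i-2}(S\times X)\longrightarrow
H^{i}(\PP(\mathscr{G}))
\end{equation}
is bijective if $\rk\mathscr{G}\geq2$. It is still injective if the rank is
one and no member of the family is locally free.

Iterating, we get the scheme $F_{\ell}(\mathscr{G})$ of chains of $\ell$
successive subsheaves of colength one. The same two statements hold for
\begin{equation}\label{eq:flag}
H^{i}(S\times X^{\ell})\oplus\bigoplus_{j=1}^{\ell}\xi_{j}H^{i-2}(S)
\longrightarrow H^{i}(F_{\ell}(\mathscr{G})).
\end{equation}
If $\Delta(v)\geq\Delta_{2}$, lower $c_{2}$ by an integer $\ell\geq0$ to get a
class $v_{0}$ with $\Delta_{2}\leq\Delta(v_{0})<\Delta_{2}+1$. For a family
$\E$ of class $v_{0}$, the last sheaves of the chains form a family of class
$v$ on $F_{\ell}(\E)$.

\begin{cor}\label{cor:desc}
Suppose that $\alpha\in H^{i}(v)$ vanishes on $F_{\ell}(\E)$ for every family
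$\E$ of $H-$semistable sheaves of class $v_{0}$ over a smooth projective
surface. Then $\alpha=0$.
\end{cor}

\begin{proof}
We use induction on $\ell$. For $\ell=0$, the class $\alpha$ is null by the
Lefschetz hyperplane theorem, and (\ref{eq:null}) applies.

For $\ell>0$, let $v_{1}$ be obtained by lowering $c_{2}$ by one. Pull $\alpha$
back to the stack $\mathfrak{P}$ of colength one subsheaves of members of
$\XX_{a_{0}}(v_{1})$. By (\ref{eq:leray}) and the K\"unneth formula, this
pull-back is given by classes in $H^{j}(v_{1})$, $j\leq2$. These vanish on
every $F_{\ell-1}(\E)$, again by (\ref{eq:leray}), so they are zero.

Every projective family of non-locally free sheaves lifts to $\mathfrak{P}$
after a projective surjective base change. Hence Proposition \ref{prop:bound}
applies.
\end{proof}

\subsection{Reduction of the rank}

Let $m$ be given by Lemma \ref{lem:sect} for $\Delta'=\Delta_{2}+1$, and put
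$v':=v-[\OO_{X}(-m)]$. If $E$ is $\mu_{H}-$semistable of class $v_{0}$, a
torsion free quotient $E/\OO_{X}(-m)$ has HN slopes between $\mu(E)$ and
$2\mu(E)+mH^{2}$. So its subsheaves of colength $\ell$ lie in
$\XX_{a_{1}}(v')$, for a constant $a_{1}$.

Choose a constant $a_{2}\geq a_{0}$ such that
$\OO_{X}(-m)\oplus F\in\XX_{a_{2}}(v)$ for all $F\in\XX_{a_{1}}(v')$. We have
$$\Delta(v')=\frac{r}{r-1}\Delta(v)+\frac{(\nu(v')+mH)^{2}}{2r}
\geq\Delta(v)+\frac{\Delta(v)-O(1)}{r}.$$
We fix $\Delta_{0}\geq\max(2,\Delta_{2},\Delta(a_{1}),\Delta(a_{2}))$ so large
that $\Delta(v)\geq\Delta_{0}$ implies $\Delta(v')\geq\Delta_{0}$.

Let $\mathfrak{S}$ be the stack of the sheaves $F\in\XX_{a_{1}}(v')$, with
their scalar automorphisms kept. Let $e\in H^{2}(\mathfrak{S})$ be the class
of the determinant of the universal sheaf at a point of $X$. Then
$$H^{i}(\mathfrak{S})=H^{i}(v')\oplus eH^{i-2}(v').$$
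Here, if $r=2$, $H^{i}(v')$ is the cohomology of a Hilbert scheme of at least
two points. Pulling back by $F\mapsto\OO_{X}(-m)\oplus F$ and projecting to the
first summand gives a map $\rho:H^{i}(v)\to H^{i}(v')$.

\begin{prop}\label{prop:rank}
If $\Delta(v)\geq\Delta_{0}$ and $H^{0}(v')=\Q$, then $\rho$ is injective.
\end{prop}

\begin{proof}
Let $\rho(\alpha)=0$. Then $\alpha$ pulls back to $we$ on $\mathfrak{S}$, where
$w\in\Q$, and $w=0$ if $i<2$.

Let $\E$ be a family of $H-$semistable sheaves of class $v_{0}$ over a smooth
projective $T$. Suppose that $\E(m)$ has a section which vanishes along no
curve in any fiber. Then $\F:=\E/\OO_{X}(-m)$ is a flat family of torsion free
sheaves. Scaling the extension class gives a family over
$T\times\mathbb{A}^{1}$ joining $\E$ to $\OO_{X}(-m)\oplus\F$. By
(\ref{eq:flag}), this identifies $H^{i}(F_{\ell}(\E))$ with
$H^{i}(F_{\ell}(\OO_{X}(-m)\oplus\F))$, compatibly with $\alpha$.

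Again by (\ref{eq:flag}), the latter group injects into $H^{i}(F_{\ell}(\F))$.
For $r=2$ this uses $c_{2}(\E_{t}(m))>0$. Since $F_{\ell}(\F)$ maps to
$\mathfrak{S}$, we get
\begin{equation}\label{eq:we}
\alpha_{|F_{\ell}(\E)}=w\cdot c_{1}(\det\E_{|T\times\{x\}}),\qquad x\in X.
\end{equation}

Apply this to $\E=\OO_{\PP^{1}}(1)\boxtimes E$, with $E$ semistable of class
$v_{0}$ (if there is no such $E$, Corollary \ref{cor:desc} gives $\alpha=0$). A
general pencil of sections of $E(m)$ provides the required section, by Lemma
\ref{lem:sect}. A fixed chain in $E$ gives a line in $F_{\ell}(\E)$ on which
$\alpha$ vanishes. The right hand side of (\ref{eq:we}) has degree $wr$ there.
So $w=0$.

Now let $T$ be any smooth projective surface. The complex $Rp_{T*}\E(m)$ is
represented by a morphism of vector bundles $K^{0}\to K^{1}$. After blowing up
$T$, which is harmless by (\ref{eq:flag}), its generic kernel extends to a
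subbundle $\mathscr{W}\subseteq K^{0}$. Then
$\mathscr{W}_{t}\subseteq H^{0}(\E_{t}(m))$ for all $t$, and
$\rk\mathscr{W}\geq\chi(\E_{t}(m))$.

By Lemma \ref{lem:sect}, the sections vanishing along a curve form a cone of
codimension at least $3$ in each $\mathscr{W}_{t}$. After twisting $\E$ by a
sufficiently ample line bundle on $T$, a general section of $\mathscr{W}$
avoids these cones. So (\ref{eq:we}) holds, and $\alpha$ vanishes on
$F_{\ell}(\E)$. Corollary \ref{cor:desc} gives $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We show by induction on $r\geq1$ that, for $\Delta\geq\Delta_{0}$, the maps
$$\Q\to H^{0}(v),\qquad H^{1}(X)\to H^{1}(v),\qquad
v^{\perp}\oplus\Lambda^{2}H^{1}(X)\to H^{2}(v)$$
are bijective. For $r=1$ this is the known cohomology of $Hilb^{n}(X)$,
$n\geq2$ (see \cite{G}). Its $H^{2}$ is the sum of $H^{2}(X)$, of
$\Lambda^{2}H^{1}(X)$, and of the line spanned by $c_{1}(\OO_{X}^{[n]})$.

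Let $r\geq2$. Each $x\in v^{\perp}$ is uniquely $x'+t[pt]$ with
$x'\in v'^{\perp}$, and $x\mapsto x'$ is bijective. As $\theta([pt])=e$ on
$\mathfrak{S}$, we have $\rho(\theta(x))=\theta(x')$. Moreover $\rho$ commutes
with $\theta$ on $H^{1}(X)$, and with products. So the composition of each of
our maps with $\rho$ is bijective, by induction. Since $\rho$ is injective, our
maps are bijective. Finally $H^{i}(M^{s})=H^{i}(v)$ by Corollary
\ref{cor:lci}.
\end{proof}

\section{The factoriality of $M$}

We now compare the Weil divisors on $M$ with the line bundles of Le Potier.

\subsection{Le Potier's construction}

Write $\MM_{\omega}(v)=[R/G]$ and $M=R/\!/G$, where $R$ is locally closed in a
Quot-scheme and $G$ is a projective linear group. Let $\E$ be the universal
quotient. For $z\in K(X)$ with $\chi(z\cdot v)=0$, the line bundle
$$\lambda(z):=\det p_{R!}(p_{X}^{*}z\cdot[\E])$$
is $G-$linearized (\cite{HL}, section 8.1), and
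$c_{1}(\lambda(z))=\theta(ch(z))$.

For $\mathscr{L}\in Pic^{G}(R)$ and a semistable sheaf $F\oplus F'$, let
$w_{\mathscr{L}}(F,F')$ be the weight on the fiber of $\mathscr{L}$ of the
one-parameter group which scales $F$.

\begin{lem}\label{lem:wt}
Let $\Delta\geq\Delta_{0}$. For every $\mathscr{L}\in Pic^{G}(R)$ there is
$x\in v^{\perp}$ such that
$w_{\mathscr{L}}(F,F')=\int ch(F)\cdot x\cdot td(X)$ for all $F,F'$. For
$\mathscr{L}=\lambda(z)$ one can take $x=ch(z)$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:B} and Corollary \ref{cor:lci}, the class
$c_{1}(\mathscr{L})\in H^{2}(\MM_{\omega}(v))$ is $\theta(x)$ plus a sum of
products of classes of degree one. The weight is its pull-back under the map
$B\mathbb{C}^{*}\to\MM_{\omega}(v)$ defined by $F\oplus F'$. Classes of degree
one pull back to zero. The class $ch(\E)$ pulls back to
$\exp(t)ch(F)+ch(F')$, where $t$ generates $H^{2}(B\mathbb{C}^{*},\Z)$.
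\end{proof}

\subsection{Weil and Cartier divisors}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Corollary \ref{cor:lci} and Theorem \ref{thm:B}, $R$ is non-empty, connected
and locally factorial. So $M$ is a normal projective variety.

The non-stable locus has codimension at least $4$ in $R$. Hence
$M\setminus M^{s}$ contains no divisor: such a divisor would be Cartier at its
general point, and would pull back to a divisor of $R$. As $R^{s}\to M^{s}$ is
a principal $G-$bundle,
$$Cl(M)=Cl(M^{s})=Pic^{G}(R^{s})=Pic^{G}(R).$$

By Kempf's lemma (\cite{DN}, Th\'eor\`eme 2.3), $\mathscr{L}$ belongs to
$Pic(M)$ if and only if the stabilizer of every polystable sheaf acts trivially
on its fiber. Such a stabilizer is $(\prod GL(n_{j}))/\mathbb{C}^{*}$. So the
condition is that $w_{\mathscr{L}}(F,F')=0$ for each stable summand $F$.

Let $W\simeq\Z^{s}$ be generated by the Chern characters of all stable factors.
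By Lemma \ref{lem:wt}, the weights define a morphism
$$Cl(M)\longrightarrow\Hom(W/\Z\,ch(v),\Z)\simeq\Z^{s-1},$$
whose kernel is $Pic(M)$. The Euler pairing is non-degenerate on the numerical
Grothendieck group $K_{num}(X)$. So the classes $\lambda(z)$ already map onto a
subgroup of finite index, and the image is free of rank $s-1$.
\end{proof}

On a regular surface, Le Potier's line bundles account for all divisors up to
multiples:

\begin{cor}
If $H^{1}(X,\OO_{X})=0$ and $\Delta\geq\Delta_{0}$, then $\lambda$ induces an
isomorphism
$$\{z\in K_{num}(X)\otimes\Q\,:\,\chi(z\cdot v)=0\}\simeq Cl(M)\otimes\Q.$$
So $Pic(M)$ has rank $\rk NS(X)+2-s$.
\end{cor}

\begin{proof}
We have $Cl(M)=Pic(U)$, with $U$ smooth and $H^{1}(U)=0$. Passing to a smooth
compactification, we see that $c_{1}:Pic(U)\otimes\Q\to H^{2}(U)$ is injective.
The isomorphism $\theta:v^{\perp}\to H^{2}(U)$ respects Hodge structures. So if
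$\theta(x)$ is the class of a divisor, the component of $x$ in $H^{2}(X)$ has
type $(1,1)$. Then $x=ch(z)$ for some $z\in K(X)\otimes\Q$. The rank of
$Pic(M)$ follows from Theorem \ref{thm:A}.
\end{proof}

\section{Appendix: Morphisms of one-dimensional sheaves}

The following bound was used in Step 4 of the proof of Proposition
\ref{prop:obs}. It contains no product of the two degrees.

\begin{lem}\label{lem:app}
Let $A,B$ be sheaves of dimension at most one on $X$, where $B$ has no
zero-dimensional subsheaf. Suppose that both are generated by $e$ elements at
the generic point of every curve. Then
$$hom(A,B)\leq e\big(3h^{1}(A)+3h^{0}(B)+\deg A+\deg B\big).$$
\end{lem}

\begin{proof}
We may assume $A$ pure. Let $G^{D}:=\mathscr{E}xt^{1}(G,K)$ be the duality on
pure one-dimensional sheaves. Put $A':=B^{D}$ and $B':=A^{D}$, so that
$h^{1}(A')=h^{0}(B)$ and $h^{0}(B')=h^{1}(A)$.

For $i\geq0$, let $A_{i}\subseteq A$ be the saturation of the subsheaf
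generated by $H^{0}(A(2^{i}))$, and put $A_{-1}:=0$. Define $A'_{i}$ in the
same way. Set
$$B_{i}:=(A'/A'_{i})^{D}\subseteq B,\qquad B'_{i}:=(A/A_{i})^{D}\subseteq B'.$$
Let $V_{i,j}$ be the space of morphisms $u$ with $u(A_{i})\subseteq B_{j}$, or
equivalently $u^{D}(A'_{j})\subseteq B'_{i}$. Then $V_{-1,-1}=\Hom(A,B)$, and
$V_{i,i}=0$ for large $i$.

Local rings at generic points of curves are discrete valuation rings. So $e$
general sections generate $A_{i-1}(2^{i})$, and likewise $A'_{i}(2^{i})$, at
these points. Evaluating on such sections gives injections
$$V_{i-1,i-1}/V_{i-1,i}\hookrightarrow
\big(H^{0}(B_{i-1}(2^{i}))/H^{0}(B_{i}(2^{i}))\big)^{\oplus e},$$
$$V_{i-1,i}/V_{i,i}\hookrightarrow
\big(H^{0}(B'_{i-1}(2^{i}))/H^{0}(B'_{i}(2^{i}))\big)^{\oplus e}.$$
Twisting by $H$ raises $h^{0}$ by at most the degree. Regrouping the terms, we
get
$$\sum_{i\geq0}\big(h^{0}(B_{i-1}(2^{i}))-h^{0}(B_{i}(2^{i}))\big)
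\leq h^{0}(B)+\deg B+\sum_{i\geq0}2^{i}\deg B_{i}.$$

For $j\leq2^{i}$, all sections of $A'(j)$ lie in $A'_{i}(j)$. Restricting to a
general curve in $|H|$ then gives
$$\deg B_{i}=\deg(A'/A'_{i})\leq h^{1}(A'(j-1))-h^{1}(A'(j)).$$
Summing over $2^{i-1}<j\leq2^{i}$ and over $i$, we find
$\sum2^{i}\deg B_{i}\leq2h^{1}(A')=2h^{0}(B)$. The same estimates hold for the
$B'_{i}$, and the lemma follows.
\end{proof}

\begin{thebibliography}{BBD}
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux
pervers}, Ast\'erisque 100 (1982).
\bibitem[De]{De} P. Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES
44 (1974).
\bibitem[Di]{Di} A. Dimca, \emph{Sheaves in Topology}, Springer (2004).
\bibitem[Do]{Do} S. Donaldson, \emph{Polynomial invariants for smooth
four-manifolds}, Topology 29 (1990).
\bibitem[Dr1]{Dr1} J.-M. Dr\'ezet, \emph{Groupe de Picard des vari\'et\'es de
modules de faisceaux semi-stables sur $\PP_{2}(\mathbb{C})$}, Ann. Inst.
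Fourier 38 (1988).
\bibitem[Dr2]{Dr2} J.-M. Dr\'ezet, \emph{Points non factoriels des
vari\'et\'es de modules de faisceaux semi-stables sur une surface rationnelle},
J. Reine Angew. Math. 413 (1991).
\bibitem[DN]{DN} J.-M. Dr\'ezet, M. S. Narasimhan, \emph{Groupe de Picard des
vari\'et\'es de modules de fibr\'es semi-stables sur les courbes
alg\'ebriques}, Invent. Math. 97 (1989).
\bibitem[ER]{ER} D. Edidin, D. Rydh, \emph{Canonical reduction of stabilizers
for Artin stacks with good moduli spaces}, Duke Math. J. 170 (2021).
\bibitem[GL]{GL} D. Gieseker, J. Li, \emph{Moduli of high rank vector bundles
over surfaces}, J. Amer. Math. Soc. 9 (1996).
\bibitem[G]{G} L. G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of
points on a smooth projective surface}, Math. Ann. 286 (1990).
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, \emph{The Geometry of Moduli Spaces of
Sheaves}, 2nd ed., Cambridge Univ. Press (2010).
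\bibitem[KLS]{KLS} D. Kaledin, M. Lehn, C. Sorger, \emph{Singular symplectic
moduli spaces}, Invent. Math. 164 (2006).
\bibitem[Ki]{Ki} F. Kirwan, \emph{Partial desingularisations of quotients of
nonsingular varieties and their Betti numbers}, Ann. of Math. 122 (1985).
\bibitem[La1]{La1} A. Langer, \emph{Semistable sheaves in positive
characteristic}, Ann. of Math. 159 (2004).
\bibitem[La2]{La2} A. Langer, \emph{Moduli spaces and Castelnuovo-Mumford
regularity of sheaves on surfaces}, Amer. J. Math. 128 (2006).
\bibitem[Li1]{Li1} J. Li, \emph{Algebraic geometric interpretation of
Donaldson's polynomial invariants}, J. Differential Geom. 37 (1993).
\bibitem[Li2]{Li2} J. Li, \emph{The first two Betti numbers of the moduli
spaces of vector bundles on surfaces}, Comm. Anal. Geom. 5 (1997).
\bibitem[Li3]{Li3} J. Li, \emph{Picard groups of the moduli spaces of vector
bundles over algebraic surfaces}, in Moduli of Vector Bundles, Dekker (1996).
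\bibitem[OG]{OG} K. O'Grady, \emph{Moduli of vector bundles on projective
surfaces: some basic results}, Invent. Math. 123 (1996).
\bibitem[Pe]{Pe} A. Perego, \emph{The 2-factoriality of the O'Grady moduli
spaces}, arXiv:0903.3211.
\bibitem[PR]{PR} A. Perego, A. Rapagnetta, \emph{Factoriality properties of
moduli spaces of sheaves on abelian and K3 surfaces}, arXiv:1103.3957.
\bibitem[SGA]{SGA} A. Grothendieck, \emph{Cohomologie locale des faisceaux
coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)},
North-Holland (1968).
\bibitem[W]{W} A. Weber, \emph{Pure homology of algebraic varieties}, Topology
43 (2004).
\bibitem[Y]{Y} K. Yoshioka, \emph{The Picard group of the moduli space of
stable sheaves on a ruled surface}, J. Math. Kyoto Univ. 36 (1996).
\bibitem[Z]{Z} K. Zuo, \emph{Generic smoothness of the moduli spaces of rank
two stable vector bundles over algebraic surfaces}, Math. Z. 207 (1991).
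\end{thebibliography}

\end{document}
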